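\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\dv{\mathrm{div}}
\newcommand{\fint}{\mathop{\rlap{\,--}\!\int}\nolimits}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Uniqueness of minimizing tangent maps from $\R^n$ into $S^{n-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $y/|y|$ is, up to orthogonal transformations, the only nonconstant tangent map from $\R^n$ to $S^{n-1}$ that minimizes the $p$-energy. This holds for all $n\geq3$ and all $p$ in an open interval containing $[n-1,n)$. We prove the same for harmonic maps from $\R^5$ to $S^4$.
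\end{abstract}

\maketitle

\section{Introduction}

In 1986, Brezis, Coron, and Lieb \cite{BCL} determined the singularities of energy minimizing maps from a three-dimensional domain into $S^2$: every blow-up is the hedgehog $y/|y|$ followed by an orthogonal transformation. The same question can be asked for maps from $\R^n$ to $S^{n-1}$ that minimize the $p$-energy $\int|\nabla U|^p$. The natural range is $n-1\leq p<n$, where point defects have finite energy and the singularities of minimizers are known to be isolated \cite{HL}. We answer the question in the whole of this range and in every dimension. We also obtain two results for smaller exponents.

The hedgehog itself is a minimizer for $1<p<n$, by work of several authors \cite{BCL,Lin,CG,HLW2,Hong}. Much less is known about its uniqueness. Hardt, Lin, and Wang \cite{HLW1} described the singularities for $p$ close to $n$. For $p=2$, Nakajima \cite{Nak} proved uniqueness when $n=4$; see also Lin and Wang \cite{LW}. To our knowledge the classification was open for general $p\in(n-1,n)$, even if $n=3$. We also know of no earlier classification for $p=n-1\geq3$, or for $p=2$ and $n\geq5$.

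One difficulty is that the $(n-1)$-energy on $S^{n-1}$ is conformally invariant, so that the identity belongs to a noncompact family of solutions. Neves and Tian \cite{NT} met the same family in their study of constant mean curvature spheres in asymptotically hyperbolic manifolds. They noticed that the Kazdan--Warner identity \cite{KW} becomes a centering condition multiplied by the mass, and so a nonzero mass removes the conformal freedom. We use this idea below the conformal exponent, with $p-(n-1)$ in the role of the mass. At and above that exponent we use a comparison inequality which is an equality for the hedgehog.

\begin{defi}
A \emph{$p$-minimizing tangent map} is a map $U\in W^{1,p}_{\rm loc}(\R^n,S^{n-1})$ that is homogeneous of degree zero and minimizes the $p$-energy with respect to compactly supported changes. It is a \emph{hedgehog} if $U(y)=Oy/|y|$ for some $O\in O(n)$.
\end{defi}

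Our results are the following.

\begin{thm}\label{main1}
For every $n\geq3$ there is $\delta>0$ with the following property. If
$$n-1-\delta<p<n,$$
then every nonconstant $p$-minimizing tangent map from $\R^n$ to $S^{n-1}$ is a hedgehog.
\end{thm}

\begin{thm}\label{main2}
Every nonconstant $2$-minimizing tangent map from $\R^5$ to $S^4$ is a hedgehog.
\end{thm}

\begin{rmk}
The constant $\delta$ comes from a compactness argument and is not explicit. Theorem \ref{main2} does not extend to $n=6$ by the same test fields, and we leave that case open.
\end{rmk}

A blow-up argument gives the structure of general minimizers.

\begin{cor}
Let $(n,p)$ be as in either theorem, and let $U$ minimize the $p$-energy among maps from an open set of $\R^n$ into $S^{n-1}$. Then the interior singular points of $U$ are isolated, and each has degree $\pm1$.
\end{cor}
\begin{proof}
Rescalings of $U$ about a singular point subconverge to a nonconstant minimizing tangent map, and the convergence is $C^1$ near the regular points of the limit \cite{HL,Luck}. The limit is a hedgehog. Hence every sufficiently small sphere about the point consists of regular points, and $U$ has degree $\pm1$ on it.
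\end{proof}

Several of our tools come from earlier work. Averaging over the center of a radial projection is due, in this setting, to Hardt, Kinderlehrer, and Lin \cite{HKL}, and an averaged competitor also appears in \cite{BCL}. Bochner's formula with a refined Kato inequality is standard in the regularity theory of maps into spheres \cite{SU,Oka,LW,MM}. The conformal test fields in Section \ref{five} go back to Xin \cite{Xin} and Leung \cite{Leung}, and are used in \cite{SU,Nak}. Centering conditions for maps between spheres occur in \cite{BCL,Ram}. Lamm, Malchiodi, and Micallef \cite{LMM} showed that the Sacks--Uhlenbeck perturbation selects the rotations among the M\"obius maps of $S^2$.

\section{Outline of the proof}

We set $m=n-1$ and write $U(y)=u(x)$, where $x=y/|y|\in S^m$. We put $\rho=|du|$ and denote the average over $S^m$ by $\fint$.

Section \ref{prelim} collects the regularity theory and two identities. In Section \ref{integral} we compare $U$ with the maps
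$$y\longmapsto\frac{|y|U(y)-a}{\big||y|U(y)-a\big|},\qquad a\in S^m.$$
If $U$ is the hedgehog these are its translates, so nothing is lost in the comparison. Averaging over $a$ gives (Proposition \ref{upper})
$$\fint\rho^p\leq\fint\E_\omega\big(1+\rho^2-|du^T\omega|^2\big)^{p/2},$$
where $\E_\omega$ is the average over unit vectors $\omega\perp u(x)$. To first order this says that a weighted mean of $\rho^2$ is at most $m$. Bochner's formula gives inequalities in the opposite direction (Proposition \ref{lower}). In Section \ref{above} we show that, for $p\geq m$ and $p>2$, the two are compatible only if $u$ is an isometry. The proof rests on an elementary inequality, which is proved in the Appendix.

Section \ref{below} treats exponents that tend to $m$ from below. The maps converge to a conformal map. The Kazdan--Warner identity reads
$$(p-m)\fint x_i\,\rho^p=0,\qquad i=1,\dots,n.$$
Since $p\neq m$, it centers the limit and also removes the conformal directions from the kernel of the linearized equation.

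In Section \ref{five} we have $p=2$ and $m=4$, and the conformal fields of $S^4$ produce eigenfields of the Jacobi operator. We subtract them from the usual test fields. The gain is estimated with a Kazdan--Warner identity for quadratic polynomials, and it forces $u$ to be linear.

\section{Preliminaries}\label{prelim}

We begin with the regularity theory \cite{HL,HKL,Luck}.

\begin{lemm}\label{reg}
Let $I\subset(1,n)$ be compact. There are positive constants $C,\alpha,\varepsilon$, depending only on $n$ and $I$, such that the following holds for $p\in I$ and every local minimizer $U:\R^n\to S^m$ of the $p$-energy.
\begin{enumerate}
\item[(i)] $\|\nabla U\|_{L^{p+\varepsilon}(B_2)}\leq C$.
\item[(ii)] If $r^{p-n}\int_{B_r(y)}|\nabla U|^p\leq\varepsilon$, then $U(y+r\,\cdot)$ has norm at most $C$ in $C^{1,\alpha}(B_{1/2})$.
\item[(iii)] If $p\geq m$, the singular set of $U$ is discrete.
\end{enumerate}
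\end{lemm}

Part (i) is Gehring's lemma applied to the Caccioppoli inequality, which holds because $S^m$ is $(m-1)$-connected. The references work with a fixed $p$, and the constants in their proofs are locally uniform in $p$. This uniformity is used only in Section \ref{below}.

For a minimizing tangent map with $p\geq m$, it follows that $u\in C^{1,\alpha}(S^m,S^m)$. It is a weak solution of
\begin{equation}\label{eq}
-\dv(\rho^{p-2}\nabla u)=\rho^pu,
\end{equation}
and so it is smooth on the open set $\{\rho>0\}$. The round metric is denoted by $g$.

The next lemma contains the identities of Kazdan--Warner type.

\begin{lemm}\label{kw}
Let $U$ be a $p$-minimizing tangent map with $u\in C^1$. Then, for $i=1,\dots,n$,
\begin{equation}\label{kw1}
(p-m)\fint x_i\,\rho^p=0.
\end{equation}
If $p=2$, we also have
\begin{equation}\label{kw2}
2\fint|du(\nabla x_i)|^2=\fint\rho^2\big(1-(m-1)x_i^2\big).
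\end{equation}
\end{lemm}
\begin{proof}
Let $X$ be a vector field on $S^m$ and let $0\leq\zeta\in C_c^\infty(0,\infty)$ be nonzero. In polar coordinates, compose $U$ with the flow of $\zeta(|y|)X$. The energy is stationary and $U$ has no radial derivative, so
$$\fint\big(\rho^p\,\dv X-p\rho^{p-2}\langle u^*g,\nabla X\rangle\big)=0.$$
Take $X=\nabla x_i$ and $X=x_i\nabla x_i$, and use $\nabla^2x_i=-x_ig$.
\end{proof}

Let $\tau_1,\dots,\tau_m$ be the eigenvalues of $\rho^{-2}u^*g$. They are nonnegative and add up to one. We set
$$s=\frac{\rho^2}{m},\qquad D=\frac m{m-1}\sum_i\Big(\tau_i-\frac1m\Big)^2\in[0,1],\qquad\tilde s=s(1-D),$$
with $\tau_i=1/m$ where $\rho=0$. Thus $u$ is a local isometry exactly when $s=1$ and $D=0$.

\begin{lemm}\label{bochner}
Let $u$ solve \eqref{eq}, and set $\mathcal B=g+(p-2)\rho^{-2}u^*g$. On $\{\rho>0\}$,
\begin{equation}\label{boch}
\dv(\rho^{p-1}\mathcal B\nabla\rho)=\rho^{p-2}\big(|\nabla du|^2+(p-2)|\nabla\rho|^2\big)-(m-1)\rho^p(\tilde s-1).
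\end{equation}
Where $\nabla\rho\neq0$, define $\theta\in[0,1]$ by $|du(\nabla\rho)|^2=\theta\rho^2|\nabla\rho|^2$. Then
\begin{equation}\label{kato}
|\nabla du|^2\geq\big(2+(2p-m-2)\theta\big)|\nabla\rho|^2.
\end{equation}
\end{lemm}
\begin{proof}
In an orthonormal frame, with the connection of $u^*TS^m$, the equation is $\nabla_i(\rho^{p-2}u_i)=0$. Commuting derivatives gives
$$\langle\nabla_i\nabla_j(\rho^{p-2}u_i),u_j\rangle=\rho^{p-2}\big((m-1)\rho^2-\rho^4+|u^*g|^2\big)=-(m-1)\rho^p(\tilde s-1).$$
Since $\langle\nabla_j(\rho^{p-2}u_i),u_j\rangle=\rho^{p-1}(\mathcal B\nabla\rho)_i$, identity \eqref{boch} follows.

For \eqref{kato}, choose $e_1=\nabla\rho/|\nabla\rho|$ and put $N_i=u_i/\rho$ and $X_{ij}=u_{ij}/|\nabla\rho|$. Then
$$|N_1|^2=\theta,\quad\sum_i|N_i|^2=1,\quad\sum_i\langle X_{1i},N_i\rangle=1,\quad\sum_iX_{ii}=-(p-2)N_1.$$
Expanding the squares, we obtain
\begin{align*}
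0&\leq|X_{11}-N_1|^2+2\sum_{j>1}|X_{1j}-N_j|^2+\sum_{j>1}|X_{jj}+N_1|^2\\
&\leq|X|^2-4-2(p-2)\theta+2+(m-2)\theta.\qedhere
\end{align*}
\end{proof}

\section{Integral estimates}\label{integral}

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Given $u\in C^1(S^m,S^m)$, let $w(y)=|y|U(y)$. For $a\in S^m$ and $R\geq2$, set
$$U_{a,R}(y)=\frac{w(y)-\zeta(|y|/R)\,a}{|w(y)-\zeta(|y|/R)\,a|}.$$
The denominator can vanish only where $|y|=1$, and $U_{a,R}=U$ outside $B_{2R}$. Let $\E_a$ be the average over $a\in S^m$, and let $e$ be a fixed unit vector. Because $|w(y)|=|y|$,
\begin{equation}\label{fub}
\int_{B_R}\E_a|w-a|^{-p}\,dy=\int_{B_R}|y-e|^{-p}\,dy<\infty\qquad\mbox{for }p<n.
\end{equation}
The map $w$ is Lipschitz, so $U_{a,R}\in W^{1,p}_{\rm loc}$ for almost every $a$. If $U$ is minimizing, it follows that
\begin{equation}\label{adm}
\E_a\int_{B_{2R}}|\nabla U_{a,R}|^p\geq\int_{B_{2R}}|\nabla U|^p\qquad\mbox{for all }R\geq2.
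\end{equation}

We call $u$ \emph{$p$-admissible} if it is a $C^{1,\alpha}$ solution of \eqref{eq} that satisfies \eqref{adm}. By rotation invariance of $\E_a$, the difference of the two sides of \eqref{adm} is the integral over $S^m$ of a function of $p$ and the singular values of $du$. This function is continuous, by dominated convergence. Hence \eqref{adm} persists when $u$ converges in $C^1$ and $p$ converges in $(1,n)$.

In the rest of this section and in the next one, $m\leq p<n$ and $u$ is $p$-admissible. We write $k=p/2$.

\begin{prop}\label{upper}
We have
$$\fint\rho^p\leq\fint\E_\omega\big(1+\rho^2-|du^T\omega|^2\big)^{k}.$$
\end{prop}
\begin{proof}
Let $r=|y|$. On $B_{2R}\setminus B_R$, Taylor expansion and $p\geq2$ show that $|r\nabla U_{a,R}|^p$ is the sum of $\rho^p$, a term linear in $a$, and $O(R^{-2})$. The linear term has average zero. So this annulus changes the difference of the two sides of \eqref{adm} by $O(R^{n-p-2})$.

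In $B_R$, write $a=zu+\sqrt{1-z^2}\,\omega$ with $\omega$ a unit vector orthogonal to $u$. For fixed $z$ the vector $\omega$ is uniformly distributed. The unit vector $U_{a,R}$ has component $-\sqrt t\,\omega$ orthogonal to $u$, where
$$t=\frac{1-z^2}{r^2-2rz+1}\in[0,1].$$
The differential of $w$ sends $x$ to $u$ and agrees with $du$ on $x^\perp$. Therefore
$$|\nabla U_{a,R}|^2=\frac{|\nabla w|^2-|\nabla w^TU_{a,R}|^2}{|w-a|^2}=\frac{\rho^2+t(1-|du^T\omega|^2)}{|w-a|^2}.$$
The $k$-th power of the numerator is convex in $t$, and so it is at most
$$\rho^p+t\Big[\big(1+\rho^2-|du^T\omega|^2\big)^k-\rho^p\Big].$$
Inserting this in \eqref{adm} and using \eqref{fub}, we obtain
$$0\leq I_R\fint\rho^p+J_R\fint\Big[\E_\omega\big(1+\rho^2-|du^T\omega|^2\big)^k-\rho^p\Big]+O(R^{n-p-2}),$$
where
$$I_R=\int_{B_R}\big(|y-e|^{-p}-|y|^{-p}\big)dy,\qquad J_R=\int_{B_R}\E_a\big(t\,|w-a|^{-p}\big)dy.$$
The number $J_R$ does not depend on $u$, and $J_R\geq J_2>0$. The function $b\mapsto\int_{B_1(b)}|y|^{-p}dy$ is smooth and even near $b=0$, so scaling gives $I_R=O(R^{n-p-2})$. Since $n-p\leq1$, we conclude by letting $R\to\infty$.
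\end{proof}

In a suitable basis, $|du^T\omega|^2=\rho^2Y$ with $Y=\sum\tau_i\omega_i^2\in[0,1]$. The fourth moments of $\omega$ give
\begin{equation}\label{var}
\E_\omega Y=\frac1m,\qquad\E_\omega\Big(Y-\frac1m\Big)^2=\frac{2(m-1)D}{m^2(m+2)}.
\end{equation}
Proposition \ref{upper} then takes the form
\begin{equation}\label{C}
\fint h\leq0,\qquad h=\frac mk\big(s^k-\E_\omega\,\xi^k\big),\qquad\xi=\frac1m+s(1-Y).
\end{equation}

We turn to the lower bounds. Set
$$\eta=\begin{cases}0&\mbox{if }m=2,\\(m-1)^{-2}&\mbox{if }m\geq3,\end{cases}\qquad\qquad W=\frac{\tilde s-\eta}{1-\eta}.$$

\begin{prop}\label{lower}
If $p>2$ and $u$ is not constant, then
$$\fint s^{k-1}(\tilde s-1)\geq0\qquad\mbox{and}\qquad\fint W_+^k\geq1.$$
\end{prop}
\begin{proof}
Let $\gamma\in\{1,2\}$. Let $\chi$ be a nondecreasing cutoff function that vanishes near $0$. Multiply \eqref{boch} by $\chi(\rho)\rho^{-\gamma}$ and integrate by parts. The term containing $\chi'$ has a favorable sign, because $\mathcal B>0$. By \eqref{kato},
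$$(m-1)\fint\chi\,\rho^{p-\gamma}(\tilde s-1)\geq\fint\chi\,K_\gamma\,\rho^{p-2-\gamma}|\nabla\rho|^2,$$
where
$$K_1=p-1+(p-m)\theta\geq p-1,\qquad K_2=p-2-(m-2)\theta\geq p-m.$$
Let $\chi$ increase to $1$. The case $\gamma=2$ gives the first assertion.

If $m\geq3$, take $\gamma=1$ and $f=\rho^{(p-1)/2}$. If $m=2$, take $\gamma=2$ and $f=\rho^{(p-2)/2}$. Then $f\in W^{1,2}(S^m)$ and
$$c\fint|\nabla f|^2\leq\fint f^2(\tilde s-1),$$
with $c=4/((m-1)(p-1))$ in the first case and $c=4/(p-2)$ in the second.

We use the sharp Sobolev inequality \cite{Beck,BVV}: for the normalized measure on $S^m$,
$$\|f\|_q^2\leq\|f\|_2^2+\frac{q-2}m\|\nabla f\|_2^2\qquad\mbox{if }2<q<\infty\mbox{ and }(m-2)q\leq2m.$$
Since $p\geq m$, we may take $q=2p/(p-2)$, and then $(q-2)/m\leq c/(1-\eta)$. H\"older's inequality now gives
$$\|f\|_q^2\leq\fint f^2W\leq\|f\|_q^2\,\|W_+\|_k.$$
As $f\neq0$, the second assertion follows.
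\end{proof}

\section{Uniqueness at and above the conformal exponent}\label{above}

The three integral estimates are linked by a pointwise inequality.

\begin{lemm}\label{alg}
Assume $p>2$. Let $\mu=0$ if $m\leq3$, and $\mu=2(m-1)/(m+2)$ if $m\geq4$. Then
$$\frac{1-\eta}k\big(W_+^k-1\big)\leq(1+\mu)h-\mu s^{k-1}(\tilde s-1),$$
and the inequality is strict where $s\neq1$.
\end{lemm}

We postpone the proof to the Appendix.

\begin{thm}\label{rigid}
Let $m\leq p<n$ and let $u$ be nonconstant and $p$-admissible. If $p>2$, then $u$ is an isometry. If $p=m=2$, then $u$ is a conformal diffeomorphism.
\end{thm}
\begin{proof}
Suppose $p>2$ and integrate the inequality of Lemma \ref{alg}. By \eqref{C} and Proposition \ref{lower}, the left side has nonnegative integral and the right side has nonpositive integral. Hence $s\equiv1$. Identity \eqref{boch} becomes
$$|\nabla du|^2+m(m-1)D=0.$$
So $u$ is a local isometry of $S^m$, and therefore an isometry.

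If $p=m=2$, Proposition \ref{upper} says that $\fint\rho^2\leq2$. Harmonic maps from $S^2$ to itself are holomorphic or antiholomorphic, with $\fint\rho^2=2|\deg u|$. Thus $|\deg u|=1$.
\end{proof}

This proves Theorem \ref{main1} for $n-1\leq p<n$, the case $(n,p)=(3,2)$ being the theorem of \cite{BCL}.

\section{Uniqueness below the conformal exponent}\label{below}

Suppose that no $\delta$ as in Theorem \ref{main1} exists. Then there are exponents $p_\ell<m$ tending to $m$, and nonconstant $p_\ell$-minimizing tangent maps $U_\ell$ that are not hedgehogs. We first show that they approach a hedgehog.

\begin{prop}\label{approx}
A subsequence of $u_\ell$ converges in $C^1(S^m)$ to an isometry.
\end{prop}
\begin{proof}
By Lemma \ref{reg} (i) and homogeneity, $du_\ell$ is bounded in $L^q(S^m)$ for some $q>m$ and all large $\ell$. For $|y|=1$ and $r<1/2$, H\"older's inequality gives
$$r^{p_\ell-n}\int_{B_r(y)}|\nabla U_\ell|^{p_\ell}\leq Cr^{p_\ell(1-m/q)}.$$
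So Lemma \ref{reg} (ii) applies at a fixed scale, and $u_\ell$ is bounded in $C^{1,\alpha}$. A subsequence converges in $C^1$ to an $m$-admissible map $u$.

Integrating \eqref{eq} gives $\fint|du_\ell|^{p_\ell}u_\ell=0$. Hence the image of $u_\ell$ lies in no open hemisphere, and $u$ is not constant. If $m\geq3$, Theorem \ref{rigid} finishes the proof.

If $m=2$, the same theorem shows that $u$ is a conformal diffeomorphism, so that
$$|du|^2=\frac{2(1-|b|^2)}{(1-\langle b,x\rangle)^2}\qquad\mbox{for some }|b|<1.$$
Because $p_\ell\neq m$, identity \eqref{kw1} yields
\begin{equation}\label{center}
\fint x\,|du_\ell|^{p_\ell}=0.
\end{equation}
In the limit we find $\fint\langle b,x\rangle|du|^2=0$, which forces $b=0$.
\end{proof}

Note that \eqref{center} holds for every $m$. We use it once more to pass from convergence to equality.

\begin{proof}[{\bf Proof of Theorem \ref{main1}}]
Compose $u_\ell$ with the orthogonal transformation that brings it closest to the identity in $L^2$. Then $u_\ell\to x$ in $C^1$, and $u_\ell-x$ is $L^2$-orthogonal to every Killing field. Set
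$$t_\ell=\|u_\ell-x\|_{W^{1,2}}>0,\qquad v_\ell=(u_\ell-x)/t_\ell.$$

Both $u_\ell$ and the identity solve \eqref{eq} with exponent $p_\ell$. Subtracting, we see that $v_\ell$ solves a linear system in divergence form. Its coefficients converge uniformly to those of the linearization of \eqref{eq} at the identity with $p=m$, and its leading coefficients are uniformly positive definite. Testing with $v_\ell$ gives $\|\nabla v_\ell\|_2\leq C\|v_\ell\|_2$.

By Rellich's theorem, a subsequence converges weakly in $W^{1,2}$ to a nonzero solution $v$ of the linearized equation. Since $2\langle u_\ell-x,x\rangle=-|u_\ell-x|^2$, the field $v$ is tangent to $S^m$. Testing the linearized equation with $v$ and integrating by parts, we obtain
$$0=\fint\Big(|\nabla v|^2-(m-1)|v|^2+\frac{m-2}m(\dv\,v)^2\Big)=\frac12\fint\Big|\mathcal L_vg-\frac2m(\dv\,v)g\Big|^2.$$
So $v$ is a conformal field. It is orthogonal to the Killing fields, and thus $v=\nabla\langle b,x\rangle$ for some $b\in\R^n$.

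Finally, \eqref{center} gives
$$\fint x\,\frac{|du_\ell|^{p_\ell}-m^{p_\ell/2}}{t_\ell}=0.$$
In the limit this becomes $\fint x\,\dv\,v=0$. But $\dv\,v=-m\langle b,x\rangle$, so $b=0$. This contradicts $v\neq0$.
\end{proof}

\section{Harmonic maps in dimension five}\label{five}

\subsection{The stability inequality}
Let $2\leq m\leq4$, and let $u:S^m\to S^4$ be a smooth nonconstant map whose homogeneous extension minimizes the Dirichlet energy. Denote by $\mathcal J$ the Jacobi operator of $u$. The second variation and the sharp Hardy inequality on $\R^{m+1}$ give \cite{SU}
$$Q(V):=\fint\big(\langle\mathcal JV,V\rangle+\Lambda|V|^2\big)\geq0,\qquad\Lambda=\frac{(m-1)^2}4,$$
for every section $V$ of $u^*TS^4$. We put
$$u_0=\fint u,\qquad\sigma=1-|u_0|^2,\qquad\mathcal E=\fint\rho^2.$$

Let $a$ run over an orthonormal basis of $\R^5$, and consider the sections
$$T_a=a-\langle a,u\rangle u,\qquad Z_a=\langle u,u_0\rangle a-\langle u,a\rangle u_0.$$
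From $\nabla T_a=-\langle a,u\rangle du$ we get $\sum_aQ(T_a)=-2\mathcal E+4\Lambda$. Each $Z_a$ comes from a rotation of the target, so $\mathcal JZ_a=0$. Moreover,
$$\sum_a\fint\langle T_a,Z_a\rangle=4|u_0|^2,\qquad\sum_a|Z_a|^2=3\langle u,u_0\rangle^2+|u_0|^2\leq4|u_0|^2.$$
Therefore
\begin{equation}\label{stab}
0\leq\sum_aQ(T_a-Z_a)\leq-2\mathcal E+(m-1)^2\sigma.
\end{equation}

The Poincar\'e inequality says that $\mathcal E\geq m\sigma>0$. This contradicts \eqref{stab} if $m=2$ or $m=3$. By dimension reduction \cite{SU}, every minimizing tangent map from $\R^5$ to $S^4$ is thus smooth away from the origin, as was known from \cite{Oka,LW}.

From now on $m=4$. Expand $u$ in spherical harmonics as
$$u=u_0+Ax+\tilde u,$$
where $\tilde u$ has only components of degree at least two. After orthogonal changes of coordinates in the domain and the target, $A=\mathrm{diag}(a_1,\dots,a_5)$. Set
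$$\beta=\frac15\sum_ia_i^2\leq1,\qquad F=\fint|d\tilde u|^2.$$
The first two nonzero eigenvalues of $S^4$ are $4$ and $10$, so
\begin{equation}\label{spec}
\mathcal E=4\beta+F,\qquad\sigma\leq\beta+F/10.
\end{equation}

Let $V_i=du(\nabla x_i)$ and $G_i=\fint|V_i|^2$. Then $\sum G_i=\mathcal E$. Each $G_i$ is positive, because a continuous map that is constant along the flow lines of $\nabla x_i$ is constant.

\begin{lemm}\label{gain}
We have
$$2\mathcal E+\frac P4\leq9\sigma,\qquad\mbox{where}\quad P=\frac{16}{25}\sum_i\frac{a_i^2}{G_i}.$$
\end{lemm}
\begin{proof}
The derivative $\partial_iU=|y|^{-1}V_i$ is a Jacobi field along $U$. This means that $\mathcal JV_i=-2V_i$. In particular $V_i$ is orthogonal to every $Z_a$, and $Q(V_i,\cdot)=\frac14\fint\langle V_i,\cdot\rangle$. For the coordinate vector $e_i$,
$$\fint\langle T_{e_i},V_i\rangle=\fint\langle\nabla\langle u,e_i\rangle,\nabla x_i\rangle=\frac45a_i.$$
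Hence
$$0\leq Q\Big(T_{e_i}-Z_{e_i}-\frac{4a_i}{5G_i}V_i\Big)=Q(T_{e_i}-Z_{e_i})-\frac{4a_i^2}{25G_i}.$$
Sum over $i$ and use \eqref{stab}.
\end{proof}

\subsection{Uniqueness}
To bound $P$ from below we must compare $G_i$ with $a_i^2$. This is where the second Kazdan--Warner identity enters.

\begin{lemm}\label{gram}
We have $\frac95a_i^2=G_i+c_i$, where
$$\beta-2F\leq c_i\leq\beta+F,\qquad\sum_ic_i=5\beta-F.$$
\end{lemm}
\begin{proof}
For a smooth map $f:S^4\to\R^5$, let
$$R_i(f)=\sum_l\fint|df(x_i\nabla x_l-x_l\nabla x_i)|^2=\fint\big(x_i^2|df|^2+|df(\nabla x_i)|^2\big).$$
The second expression shows that $0\leq R_i(f)\leq\fint|df|^2$ and $\sum_iR_i(f)=2\fint|df|^2$. Together with \eqref{kw2}, it also gives
$$G_i=3R_i(u)-\mathcal E.$$

The fields in the first expression are Killing fields, so they preserve the degree of spherical harmonics. Thus $R_i(u)=R_i(Ax)+R_i(\tilde u)$, and
$$R_i(Ax)=\frac15\sum_{l\neq i}(a_l^2+a_i^2)=\beta+\frac35a_i^2.$$
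The lemma follows with $c_i=\beta+F-3R_i(\tilde u)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
Lemma \ref{gain} and \eqref{spec} give $P\leq4\beta-\frac{22}5F$. Since $P\geq0$ and $u$ is not constant, $\beta>0$. With $\epsilon=F/\beta$, we have $\epsilon\leq10/11$ and
\begin{equation}\label{Pup}
P\leq\beta\Big(4-\frac{22}5\epsilon\Big)\leq4-\frac{22}5\epsilon.
\end{equation}

By Lemma \ref{gram}, $P=\frac{16}{45}\sum(1+c_i/G_i)$, and every term of this sum is nonnegative. We keep only the indices with $c_i\geq0$, and let $N$ be their number. These $c_i$ add up to at least $\beta(5-\epsilon)$, and each is at most $\beta(1+\epsilon)$. Hence $N\geq3$, and the Cauchy--Schwarz inequality gives
$$P\geq\frac{16}{45}\big(N+\phi(\epsilon)\big),\qquad\phi(\epsilon)=\frac{5-\epsilon}{1+\epsilon}\cdot\frac{5-\epsilon}{4+\epsilon}.$$
On $[0,1]$ both factors of $\phi$ are positive, decreasing, and convex, and so is $\phi$.

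If $\epsilon\geq2/3$, then $P>16/15$, which contradicts \eqref{Pup}. If $1/2<\epsilon<2/3$, then $\phi(\epsilon)\geq169/70$ and $P>9/5$, again contradicting \eqref{Pup}. So $\epsilon\leq1/2$, and then $N=5$. The tangent line to $\phi$ at $0$ gives
$$P\geq\frac{16}{45}\Big(5+\frac{25}4-\frac{165}{16}\epsilon\Big)=4-\frac{11}3\epsilon.$$
Comparing with \eqref{Pup}, we find $\epsilon=0$ and $\beta=1$. Thus $u=Ax$, and $|u|=1$ implies that $A$ is orthogonal.
\end{proof}

\appendix
\section{Proof of Lemma \ref{alg}}

Put $j=k-1$ and $\bar\xi=\E_\omega\xi=(1+(m-1)s)/m$. Taylor's formula reads
\begin{equation}\label{taylor}
\xi^k=\bar\xi^k+k\bar\xi^j(\xi-\bar\xi)+kj(\xi-\bar\xi)^2\int_0^1(1-t)\big(\bar\xi+t(\xi-\bar\xi)\big)^{k-2}dt,
\end{equation}
and $\xi-\bar\xi=s(1/m-Y)$.

\subsection*{The cases $m=2$ and $m=3$}
Here $0<j<1$, so the integral in \eqref{taylor} is at most its value at $\xi=0$, which is $\bar\xi^{k-2}/k$. Using $\bar\xi\geq(m-1)s/m$ and \eqref{var}, we get
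$$kh\geq m(s^k-\bar\xi^k)-\frac{2j}{m+2}s^kD.$$
It therefore suffices to prove
\begin{equation}\label{low}
(1-\eta)(W_+^k-1)\leq m(s^k-\bar\xi^k)-\frac{2j}{m+2}s^kD,
\end{equation}
with strict inequality for $s\neq1$. The left side is convex in $D$ and the right side is affine. So we only need to consider $D=0$ and $D=1$.

If $m=2$, both cases follow from $2\bar\xi^k\leq s^k+1$, which is strict for $s\neq1$.

Let $m=3$, so that $\eta=1/4$ and $1/2\leq j<1$. The function $2(10/13)^t+(4/3)^t$ is convex, and it is less than $3$ at $t=1$ and $t=2$. Hence it is less than $3$ at $t=1/j$, and H\"older's inequality gives
$$(2s+1)^k\leq\Big(\frac{13}5s^k+\frac34\Big)\Big(2\Big(\frac{10}{13}\Big)^{1/j}+\Big(\frac43\Big)^{1/j}\Big)^j<3^j\Big(\frac{13}5s^k+\frac34\Big).$$
That is, $3\bar\xi^k<\frac{13}5s^k+\frac34$. This proves \eqref{low} strictly whenever $W\leq0$, and in particular for $D=1$.

For $D=0$, let $G(s)$ be the right side of \eqref{low} minus the left side. We have just seen that $G>0$ on $[0,1/4]$. Also $G(1)=G'(1)=0$. For $s>1/4$, with $v=1/s$,
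$$\frac{s^{1-j}}{kj}G''(s)=3-\frac43\Big(\frac{2+v}3\Big)^{j-1}-\frac43\Big(\frac{4-v}3\Big)^{j-1}.$$
The right side is concave in $v\in[0,4)$ and tends to $-\infty$ as $v\to4$. It equals $1/3$ at $v=1$, and at $v=0$ it is at least $3-\frac43(\sqrt{3/2}+1)>0$. So there is $s_*\in(1/4,1)$ such that $G$ is concave on $[1/4,s_*]$ and strictly convex on $[s_*,\infty)$. It follows that $G(s)>0$ for $s\neq1$.

\subsection*{The case $m\geq4$}
Now $1\leq j\leq(m-1)/2$ and $\eta\leq1/9$. Let $\nu=(m-1)/(m+2)\geq1/2$, so that
$$\mu=2\nu,\qquad\frac{1+\mu}m=1-\nu=\frac3{m+2}.$$
At $s=0$ the lemma states that $(1+\mu)m^{-j}<1-\eta$, which is true. For $s>0$ put $z=1/s-1>-1$ and
$$\Phi(z)=\int_0^1(1+tz)^jdt,\qquad\Psi(z)=\int_0^1\Big(1+z-\frac{tz}{1-\eta}\Big)_+^jdt.$$
Then $\bar\xi=s(1+z/m)$. Since $\tilde s\leq s$, we have
$$\frac mk(s^k-\bar\xi^k)=-s^kz\,\Phi(z/m),\qquad\frac{1-\eta}k(W_+^k-1)\leq-s^kz\,\Psi(z).$$

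Because $\xi-\bar\xi\leq s/m$, the integral in \eqref{taylor} is at most
$$s^{k-2}\Big(1+\frac{z_+}m\Big)^j\int_0^1(1-t)e^{t/2}dt\leq\frac35s^{k-2}\Big(1+\frac{z_+}m\Big)^j.$$
By \eqref{var}, this gives
$$(1+\mu)\frac mk\big(\E_\omega\xi^k-\bar\xi^k\big)\leq\mu\nu s^kD\Big(1+\frac{z_+}m\Big)^j.$$
So the right side of the lemma minus the left side, divided by $s^k$, is at least
\begin{equation}\label{final}
z\,\Theta(z)+\mu D\Big[1-\nu\Big(1+\frac{z_+}m\Big)^j\Big],
\end{equation}
where $\Theta(z)=\Psi(z)-1-(1+\mu)(\Phi(z/m)-1)$. At $z=0$ this is nonnegative. We show that it is positive for $z\neq0$.

Suppose $z<0$. The function $\Psi$ is convex, $\Psi(0)=1$, and
$$\Psi(-1)=\frac{(1-\eta)^{-j}}k\leq\frac1{k(1-j\eta)}\leq\frac6{5k}.$$
Also $\Phi(z/m)-1\geq jz/(2m)$. Since $m+2\geq2k+1$ and $k\geq2$,
$$\Theta(z)\leq z\Big(1-\frac6{5k}-\frac{3j}{2(2k+1)}\Big)\leq z\Big(\frac14-\frac3{10k}\Big)<0.$$
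The bracket in \eqref{final} is positive as well, so \eqref{final} is positive.

Suppose $z>0$, and write $M=\Phi(z)-1\geq jz/2$. Split the integral defining $\Psi$ at $t=1-\eta$ and use Bernoulli's inequality on the second part. This gives
$$\Psi(z)-1\geq(1-\eta)M-\frac{jz\eta^2}{2(1-\eta)}\geq\frac{1-2\eta}{1-\eta}M\geq\frac78M.$$
By convexity, $\Phi(z/m)-1\leq M/m$. Hence
$$\Theta(z)\geq\Big(\nu-\frac18\Big)M\geq\frac34\nu M>0.$$
If $z\leq2(1-\nu)$, then $\nu(1+z/m)^j\leq\nu e^{1-\nu}\leq1$, and we are done. Otherwise $z>6/(m+2)$. By convexity again,
$$\Big(1+\frac zm\Big)^j-1\leq\frac2m\Big[\Big(1+\frac z2\Big)^j-1\Big]\leq\frac{2M}m.$$
So \eqref{final} is at least
$$\frac{9\nu M}{2(m+2)}-\frac{4\nu^2M}m\geq\frac{\nu M}{2(m+2)}>0.$$
This completes the proof. \qed

\end{document}
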